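\documentclass[11pt]{article}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.25in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\rth}{\R^3}
\newcommand{\cC}{{\cal C}}
\newcommand{\cS}{{\cal S}}
\newcommand{\cE}{{\cal E}}
\newcommand{\cF}{{\cal F}}
\newcommand{\Wb}{\overline{W}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assertion}[theorem]{Assertion}

\newcommand{\qed}{\hfill\penalty10000\raisebox{-.09em}{$\Box$}\par\medskip}
\newenvironment{proof}{\smallskip\noindent{\it Proof.}\hskip \labelsep}{\qed}

\begin{document}
\title{The Flux Theorem for properly embedded $CMC$ surfaces in $\R^3$}
\author{Claude}
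\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be a connected, properly embedded surface in $\rth$ with nonzero constant mean curvature. The forces of $M$ are the fluxes of those cycles which bound on its mean convex side. We prove that $M$ has a plane of Alexandrov symmetry orthogonal to a vector $e$ if and only if its forces are orthogonal to $e$, and that it is enough to test this outside a compact set. No assumption is made on the topology, curvature or area growth of $M$. It follows that $M$ is a sphere or a Delaunay surface if its forces are all parallel, and that the flux of $M$ has rank three if $M$ has positive genus. The proof rests on a Hardy inequality on the cut locus of the mean convex side.

\vspace{.1cm} \noindent{\it Mathematics Subject Classification:} Primary 53A10, Secondary 49Q05, 53C42
\end{abstract}

\section{Introduction.}

One of the basic questions about a connected, properly embedded surface $M\subset\rth$ of nonzero constant mean curvature ($CMC$) is how much of its geometry is determined by its conserved quantities. The simplest of these is the flux, a vector attached to each homology class of closed curves on $M$. When the curve bounds on the mean convex side of $M$, its flux is the force which one part of the surface exerts on another across a neck. In this paper we show that the linear span of these forces determines the planes of Alexandrov symmetry of $M$:

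\begin{quote}
{\it $M$ has a horizontal plane of Alexandrov symmetry if and only if its forces outside some compact set are horizontal.}
\end{quote}

The surface may have infinite genus, uncountably many ends, unbounded curvature and arbitrary area growth. Nothing is assumed about its position in space: that it lies in a slab is part of the conclusion. From this statement we obtain a classification by rank:

\begin{quote}
{\it The forces of $M$ have rank zero exactly when $M$ is a sphere, and rank one exactly when $M$ is a Delaunay surface\footnote{By a {\it Delaunay surface} we mean an unduloid or a round cylinder.}.}
\end{quote}
\begin{quote}
{\it The fluxes of all cycles on $M$ have rank at most two exactly when $M$ is a symmetric bigraph over a simply-connected planar domain. In particular, they have rank three if $M$ has positive genus.}
\end{quote}

These results make up Theorem~\ref{main}, which we call the Flux Theorem.

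For surfaces of finite topology, such statements follow from the structure theory of Alexandrov~\cite{al}, Meeks~\cite{me} and Korevaar-Kusner-Solomon~\cite{kks}. There one first confines each annular end to a solid cylinder and then uses moving planes. Their theorems on surfaces with zero, one, two and three ends are special cases of the Flux Theorem (Corollary~\ref{cor}). For infinite topology and bounded curvature, Meeks and Tinaglia~\cite{mt} found growth conditions under which some translational limit of $M$ has a plane of Alexandrov symmetry or is a Delaunay surface. The Flux Theorem gives necessary and sufficient conditions for $M$ itself to have these properties. To our knowledge, the passage from horizontal forces to symmetry was previously known only for finite topology.

For minimal surfaces, the study of flux of low rank goes back to L\'opez-Ros~\cite{lr} and P\'erez-Ros~\cite{pr}, and a classification by rank was proposed by Meeks and Rosenberg in their Geometric Flux Conjecture (see~\cite{mp}). The Flux Theorem solves the corresponding problem for nonzero mean curvature. Embeddedness is essential: answering a question of Smyth and Tinaglia~\cite{st}, Hoffmann, Sageman-Furnas and Szewieczek~\cite{hss} have constructed complete immersed $CMC$ cylinders with zero flux.

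In section~\ref{s2} we state the theorem. In section~\ref{s3} we transfer the flux from $M$ to the cut locus of its mean convex side. There it becomes a nonnegative measure $\mu$, which vanishes only if $M$ has a horizontal plane of symmetry. If the forces are horizontal, the transferred flux has a potential. In section~\ref{s4} we bound this potential in terms of $\mu$ by a Hardy inequality whose constants do not depend on $M$; this is the main step. In section~\ref{s5} we deduce that $\mu=0$. We also prove a local version, in which the failure of symmetry is exponentially small in the radius of a ball where the forces are horizontal.

Several ideas come from earlier work. That the force across a planar cut has a sign is due to Korevaar and Kusner~\cite{kk}. The normal segments from $M$ to its cut locus are those of Heintze-Karcher~\cite{hk} and Montiel-Ros~\cite{mr}. Deforming a union of balls by moving their centers recalls the formula of Csik\'os~\cite{cs}. Pairs of points touching one inscribed ball are central to the two-point arguments of Andrews~\cite{an} and Brendle~\cite{br}. Niu~\cite{ni} recently used the inscribed radius to replace area bounds by volume bounds for properly embedded $CMC$ hypersurfaces, and we use the same device in~\eqref{vol}.

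\section{The Flux Theorem for $CMC$ surfaces of arbitrary topology.}\label{s2}

Throughout the paper, $M\subset\rth$ is a connected, properly embedded surface without boundary, scaled to have constant mean curvature one. We write $W$ for the open domain on its mean convex side and $N$ for the unit normal pointing out of $W$. The shape operator $A=dN$ has eigenvalues $k_1\geq k_2$ with $k_1+k_2=2$. The open ball of center $x$ and radius $R$ is $\B(x,R)$, and $\B(R)=\B(0,R)$.

If $p$ is the position vector of $M$, the $\rth$-valued one-form
$$\Phi=(N-p)\times dp$$
is closed. The {\it flux} of a one-cycle $\gamma$ in $M$ is $F(\gamma)=\int_\gamma\Phi$; see~\cite{kks}.

\begin{definition}{\rm
\begin{enumerate}
\item The {\em flux space} $\cF(M)\subset\rth$ is the span of the fluxes of all cycles in $M$.
\item For an open set $O\subset\rth$, a {\em force of $M$ in $O$} is the flux of a cycle in $M\cap O$ which is homologous to zero in $\Wb\cap O$. The {\em force space} $V(M)$ is the span of the forces of $M$ in $\rth$.
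\item The {\em asymptotic force space} $V_\infty(M)$ is the intersection, over all compact sets $K\subset \rth$, of the spans of the forces of $M$ in $\rth-K$.
\end{enumerate}}
\end{definition}

Thus $V_\infty(M)\subset V(M)\subset\cF(M)$. The spans in item~3 decrease as $K$ increases, so $V_\infty(M)$ is equal to one of them.

The plane $P=\{x_3=0\}$ is a {\it plane of Alexandrov symmetry} for $M$ if
$$\Wb=\{(x',x_3)\mid x'\in\Delta,\ |x_3|\leq h(x')\},$$
where $\Delta\subset P$ is a closed smooth domain and $h\geq0$ is continuous and vanishes exactly on $\partial\Delta$. We then call $M$ a {\it symmetric bigraph} over $\Delta$. The same terms are used for any other plane.

\begin{theorem}[Flux Theorem]\label{main}
Let $M\subset\rth$ be a connected, properly embedded surface of constant mean curvature one. Then the following statements hold.
\begin{enumerate}
\item \label{i1} $M$ has a plane of Alexandrov symmetry orthogonal to a unit vector $e$ if and only if $e\perp V_\infty(M)$. In this case $M$ lies within distance one of the plane.
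\item \label{i2} $V_\infty(M)=V(M)$. Furthermore:
\begin{enumerate}
\item $\dim V(M)=0$ if and only if $M$ is a round sphere.
\item $\dim V(M)=1$ if and only if $M$ is a Delaunay surface.
\item $\dim V(M)=2$ if and only if $M$ has a plane of Alexandrov symmetry and is not a surface of revolution.
\end{enumerate}
\item \label{i3} $\cF(M)\neq\rth$ if and only if $M$ is a symmetric bigraph over a simply-connected domain. In this case $M$ has genus zero and $\cF(M)=V(M)$.
\end{enumerate}
\end{theorem}

The first item of the next corollary collects the classical theorems of~\cite{al,me,kks}. The second extends them to surfaces with infinitely many ends. The theorem and the corollary are proved in section~\ref{s5}.

\begin{corollary}\label{cor}
Let $M$ be as in Theorem~\ref{main} and of finite genus.
\begin{enumerate}
\item If $M$ is compact, then it is a sphere. It cannot have exactly one end. If it has two ends, then it is a Delaunay surface. If it has three, then it has a plane of Alexandrov symmetry.
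\item Suppose $M$ has exactly one limit end. Then the fluxes of its annular ends are not all parallel. If they lie in a plane, then $M$ has a plane of Alexandrov symmetry parallel to it.
\end{enumerate}
\end{corollary}

\section{The balancing formula on the cut locus.}\label{s3}

In this section and the next, we assume that $M$ is not a surface of revolution.

For $p\in M$, let $\B(c(p),\rho(p))$ be the largest ball in $W$ tangent to $M$ at $p$, so that $c=p-\rho N$. The set $\cC=c(M)$ is the {\it cut locus}. On $\cC$ we also write $\rho$ for the distance to $M$. We use the following standard facts. The function $\rho$ is positive and continuous, and $\lambda_i=1-\rho k_i\geq0$. For $x\in\cC$, the set $c^{-1}(x)$ consists of the points of $M$ nearest to $x$. If $\lambda_1(p)>0$, then $c^{-1}(c(p))$ has at least two points. The open segments from $p$ to $c(p)$ are pairwise disjoint, and $W$ is the union of the balls $\B(c(p),\rho(p))$.

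Since $k_1\geq1$, we have $\rho\leq1$, and so $c$ is proper. Since $M$ is not a sphere, the maximum principle gives $\rho<1$. We set
$$a=\rho(1-\rho)>0.$$

\begin{lemma}\label{focal}
The set $\{\lambda_1=0\}$ has empty interior in $M$.
\end{lemma}

\begin{proof}
Suppose it contains an open set $U$. There are no umbilics in $U$, because $\rho<1$. Let $\gamma$ be a unit speed line of curvature for $k_1$, with $\gamma(0)=p\in U$. Then
$$0\leq|\gamma(t)-c(p)|^2-\rho(p)^2=-\tfrac13\rho(p)\,(k_1\circ\gamma)'(0)\,t^3+O(t^4).$$
So $k_1$ is constant along these lines, and hence so is $c=p-N/k_1$. In suitable conformal curvature line coordinates, the metric is $e^{2v}|dz|^2$ and the principal curvatures are $1\pm e^{-2v}$. Thus both fundamental forms are invariant under translation along the $k_1$-lines. These translations are induced by a one-parameter group of rigid motions. The group fixes the points $c(p)$, so it consists of rotations. By analyticity $M$ is a surface of revolution, a contradiction.
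\end{proof}

Since $M$ is real analytic, $c$ is a proper subanalytic map. By the stratification and triangulation theorems for such maps and sets~\cite{ha,hi}, $\cC$ has a locally finite subanalytic triangulation with analytic open simplices, and $M$ has a locally finite stratification compatible with $\{\lambda_1=0\}$, with the following property: $c$ maps each stratum by an analytic submersion onto an open simplex, and this map is a diffeomorphism when the dimensions agree. We call the open two-simplices {\it sheets} and the open one-simplices {\it edges}. The union of the sheets is denoted by $\cS$.

On each stratum of $M$, the center $x=c(p)$ satisfies
\begin{equation}\label{dc}
dx=(I-\rho A)\,dp-N\,d\rho,\qquad\mbox{and so}\qquad d\rho=-\la N,dx\ra .
\end{equation}
By Lemma~\ref{focal}, $\lambda_1>0$ on the two-dimensional strata. Hence these are exactly the strata which map onto sheets.

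\smallskip\noindent{\it Sheets.} Orient a sheet $S$ by a unit normal $\omega$, and let $u=-\nabla^S\rho$. By~\eqref{dc}, the normal $N$ at any point of $c^{-1}(x)$ has tangential part $u$. So there are exactly two such points $p_+,p_-$, and their normals satisfy
$$N_\pm=u\pm s\,\omega,\qquad s=\sqrt{1-|u|^2}>0,\qquad p_+-p_-=2\rho s\,\omega .$$
Reversing $\omega$ exchanges $p_+$ and $p_-$. Orient $M$ by $N$. By~\eqref{dc}, the map $p_+\colon S\to M$ preserves orientation, $p_-$ reverses it, and for both maps the area elements are related by $s\,dA=\lambda_1\lambda_2\,dA_M$. The function $\det(I-tA)$ decreases on $[0,\rho]$. Computing the volume swept out by the segments from $p$ to $c(p)$, we therefore obtain
\begin{equation}\label{vol}
\int_{\cS\cap\B(R)}\rho s\,dA\leq\tfrac12\,{\rm Volume}(\B(R+1)).
\end{equation}

\smallskip\noindent{\it Edges.} Orient an edge $I$ by a unit tangent $\tau$. Its preimage consists of finitely many arcs $p_1,\ldots,p_m\colon I\to M$, with normals $N_1,\ldots,N_m$. By~\eqref{dc}, $\la N_i,\tau\ra=-d\rho(\tau)$ for every $i$. So the $N_i$ lie on a circle in a plane orthogonal to $\tau$. We number them counterclockwise about $\tau$, with indices modulo $m$, and we write $|\Pi|$ for the area of the polygon $\Pi$ which they span.

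\smallskip
A {\it chord} is a point $(p,p',x,\rho)\in M\times M\times\rth\times(0,1)$ with $c(p)=c(p')=x$ and $\rho=\rho(p)$; we allow $p=p'$. An {\it odd form} is a one-form $\beta=\beta_0\,d\rho+\sum_{j}\beta_j\,dx_j$ whose coefficients are $C^1$ near the set of chords, change sign when $p$ and $p'$ are exchanged, and vanish for $|x|$ large. Functions and forms defined near the chords are pulled back to an oriented sheet by setting $(p,p')=(p_+,p_-)$. For an odd form, $\int_Sd\beta$ does not depend on the orientation of $S$.

\begin{lemma}\label{stokes}
There are integers $n_I\geq0$ such that for every odd form $\beta$,
$$\int_{\cS}d\beta=\sum_In_I\int_I\ \sum_{i=1}^m\beta(p_{i+1},p_i).$$
\end{lemma}

\begin{proof}
We use the following facts~\cite{pa}. A bounded subanalytic surface has finite area. Near all but finitely many of its frontier points it is a finite union of $C^1$ surfaces with boundary, and Stokes' formula holds on it.

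The fibers of $c$ over an edge are finite, so $p_\pm$ extend continuously to each edge of a sheet $S$. Apply Stokes' formula to the image of $S$ in the set of chords. The part of its boundary which lies over vertices contributes nothing, since $x$ and $\rho$ are locally constant there. It remains to add up the contributions of the sheets adjacent to one edge $I$.

Orient such a sheet so that it induces the orientation $\tau$ on $I$. At a generic point of $I$, its inward conormal is $v=\omega\times\tau$. The one-sided derivative of the distance to $M$ in the direction $v$ is $-\max_i\la N_i,v\ra$. Computed along the sheet, the same derivative is $-\la N_\pm,v\ra$. Hence $N_+$ and $N_-$ both maximize $\la\cdot,v\ra$ on $\Pi$. Also $N_+-N_-$ is a nonnegative multiple of $\omega$. So either $p_+=p_-$ on $I$, in which case $\beta$ vanishes there, or $(p_+,p_-)=(p_{i+1},p_i)$ for some $i$.

Let $n_i$ be the number of sheets of the second kind with index $i$. As a locally finite chain, $M$ is the sum over all sheets of $p_+(S)-p_-(S)$. The coefficient of $p_i(I)$ in its boundary is $n_{i-1}-n_i$. Since $M$ has no boundary, the $n_i$ have a common value $n_I$.
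\end{proof}

We next introduce some quadratic forms on a sheet. For a tangent vector $v$, let $v_1,v_2$ be its components in a principal frame of $M$ at $p_+$ or at $p_-$. Put
$$g(v,v)=v_1^2+v_2^2=|v|^2-\la u,v\ra^2,\qquad q_\pm(v,v)=\frac{\lambda_2}{\lambda_1}v_1^2+\frac{\lambda_1}{\lambda_2}v_2^2,\qquad q=\frac{q_++q_-}2 .$$
The form $g$ is the same for both points, while $q_\pm$ is computed at $p_\pm$. By~\eqref{dc}, $dp_\pm(v)$ has components $v_i/\lambda_i$. Using $k_1+k_2=2$, one finds
\begin{equation}\label{q}
\la(1-2\rho)\,dp_\pm(v)+\rho\,dN_\pm(v),w\ra=q_\pm(v,w),
\end{equation}
\begin{equation}\label{dN}
2a\,\frac{k_1}{\lambda_1}=\frac{\lambda_2}{\lambda_1}-1+2\rho,\qquad
2a\,\la du(v),w\ra=q(v,w)-(1-2\rho)\,g(v,w).
\end{equation}
The first identity in~\eqref{dN} also holds with the indices exchanged.

For a tangent field $Z$, write $*Z=\la\omega\times Z,\cdot\ra$. Then $\alpha\wedge *Z=\alpha(Z)\,dA$ for every one-form $\alpha$, and $d*Z=\dv Z\,dA$. Let $e_3=(0,0,1)$ and
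$$\xi=e_3\times\omega,\qquad Y=2s\,q(\xi,\xi)\geq0 .$$
Note that $dx_3=*\xi$, and that $Y$ vanishes exactly where the sheet is horizontal.

\begin{definition}{\rm
The measure $\mu$ on $\cC$ is $Y\,dA$ on the sheets, and $2n_I\,a\,|\Pi|\,\tau_3^2$ times arc length on each edge $I$. It gives no mass to the vertices.}
\end{definition}

Let $\Phi_3=\la\Phi,e_3\ra$, and define an antisymmetric function on $M\times M$ by
$$E(p,p')=\Big\la p'\times p-\frac{N(p)+N(p')}2\times(p-p'),\ e_3\Big\ra .$$
A {\it test form} or {\it test function} is a smooth one-form or function of $(x,\rho)\in\rth\times(0,1)$ which vanishes for $|x|$ large. For a test form $\alpha$, set
$$J(\alpha)=\int_{\cS}(p_+^*\Phi_3-p_-^*\Phi_3)\wedge\alpha-\int_{\cS}E\,d\alpha .$$

\begin{lemma}[Balancing formula]\label{bal}
The measure $\mu$ is locally finite. For every test function $\varphi$,
$$J(d\varphi)=0\qquad\mbox{and}\qquad J(\varphi\,dx_3)=\int\varphi\,d\mu .$$
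\end{lemma}

\begin{proof}
We have $J(d\varphi)=\int_M\Phi_3\wedge d(\varphi(c,\rho))$. This vanishes by Stokes' formula on the graph of $(c,\rho)$, since $\Phi_3$ is closed.

Differentiating $E$ on a sheet, we see that $p_+^*\Phi_3-p_-^*\Phi_3+dE$ is the third component of
$$s\omega\times(dp_++dp_-)+(p_+-p_-)\times(du-dp_+-dp_-)=s\omega\times\sum_\pm\big((1-2\rho)\,dp_\pm+\rho\,dN_\pm\big).$$
So by~\eqref{q},
\begin{equation}\label{psi}
p_+^*\Phi_3-p_-^*\Phi_3+dE=2s\,q(\xi,\cdot).
\end{equation}
The wedge product of this form with $dx_3$ is $Y\,dA$. In particular $Y\,dA$ is the pullback of a smooth form defined near the chords, and so $\mu$ is locally finite.

On an edge we have $p_i=x+\rho N_i$ and $\sum_i N_i\times N_{i+1}=2|\Pi|\tau$. Hence
\begin{equation}\label{sumE}
\sum_iE(p_{i+1},p_i)=2(\rho^2-\rho)|\Pi|\tau_3=-2a|\Pi|\tau_3 .
\end{equation}
The second formula of the lemma follows from~\eqref{psi}, \eqref{sumE} and Lemma~\ref{stokes}, applied to the odd form $E\varphi\,dx_3$.
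\end{proof}

The next lemma is the only place where the hypothesis on the forces is used. For an open set $O\subset\rth$, let $O'=\{x\mid\overline{\B}(x,1)\subset O\}$.

\begin{lemma}\label{pot}
Suppose that the forces of $M$ in $O$ are horizontal. Then there is a smooth antisymmetric function $\eta(p,p')$, defined near the chords with $x\in O'$, with the following properties.
\begin{enumerate}
\item On the sheets, $d\eta=2s\,q(\xi,\cdot)$.
\item On the edges, $\sum_i\eta(p_{i+1},p_i)=-2a|\Pi|\tau_3$.
\item $\eta=O(|p-p'|^3)$, locally uniformly near the diagonal.
\item $J(\alpha)=-\int_{\cS}\eta\,d\alpha$ for every test form $\alpha$ whose support lies over $O'$.
\end{enumerate}
\end{lemma}

\begin{proof}
The class of $\Phi_3$ vanishes on the kernel of $H_1(M\cap O,\R)\to H_1(\Wb\cap O,\R)$, so it extends to a cohomology class on $\Wb\cap O$. Thicken $\Wb\cap O$ to an open set by adding an exterior collar. On this set choose a closed one-form $\Omega$ in the extended class. After adding an exact form, we may assume that $\Omega$ restricts to $\Phi_3$ on $M\cap O$.

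Let $\eta^0(p,p')$ be the integral of $\Omega$ over the segment from $p'$ to $p$, and put $\eta=\eta^0+E$. On the sheets, $d\eta^0=p_+^*\Phi_3-p_-^*\Phi_3$. On the edges, $\sum_i\eta^0(p_{i+1},p_i)=0$, because the $p_i$ lie in a closed ball contained in $\Wb\cap O$. Items~{\it 1} and~{\it 2} now follow from~\eqref{psi} and~\eqref{sumE}. Item~{\it 4} is Lemma~\ref{stokes} for the odd form $\eta^0\alpha$.

At a point $(p,p)$ of the diagonal, $d\eta(v,0)=\Phi_3(v)+\la p\times v-N\times v,e_3\ra=0$. In a chart, $\eta(z+\zeta,z-\zeta)$ is therefore an odd function of $\zeta$ with no linear term. This proves item~{\it 3}.
\end{proof}

\section{A Hardy inequality on the cut locus.}\label{s4}

From now on, $C$ denotes a positive universal constant whose value may change from line to line. On a sheet, let $T$ be the trace of $q$ with respect to $g$, and set
$$\Lambda=T-2+4\rho+\frac{2\,q(u,u)}{s^2}.$$
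The forms $q_\pm$ have determinant one with respect to $g$. So $q$ has determinant at least one, $T\geq2$, and the eigenvalues of $q$ lie in $[1/T,T]$. Since $s^2|v|^2\leq g(v,v)\leq|v|^2$, we have
\begin{equation}\label{ineq}
\frac{s^2|v|^2}{T}\leq q(v,v)\leq T|v|^2,\qquad 4\rho\leq\Lambda,\qquad\rho T\leq\Lambda,\qquad|u|^2\leq\Lambda .
\end{equation}
To check the last inequality when $u\neq0$, let $t=q(u,u)/g(u,u)$ and note that $g(u,u)=s^2|u|^2$. Then $T\geq t+1/t$, and so $\Lambda\geq|u|^2(3t+1/t-2)\geq|u|^2$.

We exhaust $\cC$ by the sublevel sets of
$$f=r+b\sqrt\rho,\qquad r=\sqrt{1+|x|^2},$$
where $b\geq4$ is a universal constant fixed in Assertion~\ref{sheet} below.

\begin{theorem}\label{hardy}
Suppose that the forces of $M$ in $O$ are horizontal. Let $\eta$ be given by Lemma~\ref{pot}, and set
$$X=\frac{\Lambda\,\eta^2}{a^2s^3}.$$
There is a locally finite measure $\sigma$ on $\cC\cap O'$ with the following property. Let $w\colon\R\to[0,\infty)$ be smooth and vanish near $+\infty$, and suppose that the support of $w(f)$ in $\cC$ lies in $O'$. Then
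$$\int_{\cS}w(f)\,X\,dA\leq C\int w(f)\,d\mu+\int\max\{w'(f),0\}\,d\sigma .$$
\end{theorem}

The point of this statement is that no error arises where $w$ decreases. This is what will allow us to proceed without any information on the growth of $\eta$ or of the area of $M$.

\medskip\noindent{\it Proof of Theorem~\ref{hardy}.}
We integrate by parts against a weighted multiple of $u$, tilted so that it points into the sublevel sets of $f$. Let
$$y=\frac{2\sqrt\rho}{b}\,\frac xr,\qquad\mbox{so that}\quad|y|\leq\frac12,$$
and let $y^\top$ be the part of $y$ tangent to the sheet. Define
$$Z=(1-\la y,u\ra)\,u-s^2y^\top,\qquad Q=(1-\la y,N_+\ra)(1-\la y,N_-\ra),\qquad G=\frac1{as^3},$$
and let $\vartheta=GQ*Z$.

Choose a positive orthonormal frame of the sheet in which $u=(|u|,0)$ and $y^\top=(y_1,y_2)$. Then $Z=(|u|-y_1,-s^2y_2)$. Since $\nabla^Sf=\frac{b}{2\sqrt\rho}(y^\top-u)$, we obtain
\begin{equation}\label{inward}
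df(Z)=-\frac b{2\sqrt\rho}\big((|u|-y_1)^2+s^2y_2^2\big)\leq0 .
\end{equation}
Evaluation on the same frame shows that $*Z=\la\omega\times(u-y),\,dx+y\,d\rho\ra$. Hence
\begin{equation}\label{theta}
\vartheta=\frac{8\,Q\,\det(N_+-y,\ N_--y,\ dx+y\,d\rho)}{a\,|N_+-N_-|^4}.
\end{equation}

The first assertion treats the sheets.

\begin{assertion}\label{sheet}
If $b$ is a sufficiently large universal constant, then
$$\dv(GQZ)\geq\frac{\Lambda}{4a^2s^3}\qquad\mbox{and}\qquad|GQ\,\eta\,d\eta(Z)|\leq C\sqrt{XY}.$$
\end{assertion}

\begin{proof}
Let $k=q(u,u)/s^2$. The Euclidean traces of $q$ and $g$ are $T-k$ and $1+s^2$. From~\eqref{dN}, $s^2=1-|u|^2$ and $d\rho(u)=-|u|^2$, we get
\begin{align*}
2a\dv u&=T-k-(1-2\rho)(1+s^2),\\
2a\,(d\log s)(u)&=(1-2\rho)|u|^2-k,\\
a\,(d\log a)(u)&=-(1-2\rho)|u|^2 .
\end{align*}
These three formulas combine to give
\begin{equation}\label{divu}
\dv(Gu)=\frac{G}{2a}\big(T+2k-2(1-2\rho)\big)=\frac\Lambda{2a^2s^3}.
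\end{equation}

We now estimate the effect of $y$. Let $D=|dN_+|+|dN_-|$, where all derivatives are taken on the sheet and the norms are operator norms. For $t>0$ and $\delta=t+1/t-2$, one has $|t-1|\leq\delta+\sqrt\delta$. If $t$ is one of the ratios $\lambda_i/\lambda_j$ at $p_\pm$, then $\delta\leq2(T-2)\leq2\Lambda$. So~\eqref{dN} gives $aD\leq C(\Lambda+\sqrt\Lambda)$. We also have
$$|y|\leq\frac{2\sqrt\rho}b,\qquad|dy|\leq\frac Cb\Big(\sqrt\rho+\frac{|u|}{\sqrt\rho}\Big),\qquad\sqrt\rho\leq\min\{1,\sqrt\Lambda\},\qquad a\leq\rho .$$
Together with~\eqref{ineq}, these bounds imply
\begin{equation}\label{small}
|dy|+|y|D+\frac{|y||u|}a\leq\frac{C\Lambda}{ba}.
\end{equation}

Write
$$GQZ=Q_1\,Gu-\frac{Q\,y^\top}{as},\qquad Q_1=Q\,(1-\la y,u\ra).$$
We have $|Q_1-1|\leq C/b$ and $|dQ|+|dQ_1|\leq C(|dy|+|y|D)$. By~\eqref{divu} and~\eqref{small}, the divergence of the first term differs from $\Lambda/(2a^2s^3)$ by at most $C\Lambda/(ba^2s^3)$.

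For the second term, $2s\omega=N_+-N_-$ gives $|ds|+s|d\omega|\leq D$. Hence $|\dv y^\top|\leq C(|dy|+|y|D/s)$. Since also $|da|\leq|u|$,
$$\Big|\dv\frac{Q\,y^\top}{as}\Big|\leq\frac C{as}\Big(|dy|+\frac{|y|D}s+\frac{|y||u|}a\Big)\leq\frac{C\Lambda}{ba^2s^3}.$$
The constants $C$ in these estimates do not depend on $b\geq4$. This proves the first inequality for $b$ large.

By~\eqref{ineq} and the definition of $\Lambda$, we have $q(u,u)\leq s^2\Lambda$ and $q(y^\top,y^\top)\leq\rho T\leq\Lambda$. So $q(Z,Z)\leq Cs^2\Lambda$, and
$$|d\eta(Z)|=2s\,|q(\xi,Z)|\leq Cs^2\sqrt{\Lambda\,q(\xi,\xi)} .$$
This gives the second inequality.
\end{proof}

The second assertion treats the edges. Individual terms of the sum below can be negative. The factor $Q$ was chosen to make the sum covariant under M\"obius transformations of the sphere.

\begin{assertion}\label{edge}
Let $N_1,\ldots,N_m$, $m\geq3$, be distinct unit vectors with $\la N_i,\tau\ra=\nu$, numbered counterclockwise about the unit vector $\tau$ and spanning a polygon $\Pi$. Let $|y|\leq\frac12$ and $Q_i=(1-\la y,N_i\ra)(1-\la y,N_{i+1}\ra)$. Then for all real numbers $\eta_1,\ldots,\eta_m$,
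$$\sum_i\frac{Q_i\det(N_i-y,\ N_{i+1}-y,\ \tau-\nu y)}{|N_{i+1}-N_i|^4}\ \eta_i^2\ \geq\ -\frac C{|\Pi|}\Big(\sum_i\eta_i\Big)^2 .$$
\end{assertion}

\begin{proof}
First let $y=0$. Let $R$ be the radius of the circle through the $N_i$, and let $2\theta_i$ be the angle from $N_i$ to $N_{i+1}$ on this circle. Then $\sum\theta_i=\pi$ and $|\Pi|=\frac12R^2\sum\sin2\theta_i$. The coefficient of $\eta_i^2$ is $\cos\theta_i/(8R^2\sin^3\theta_i)$. There is nothing to prove unless some angle, say $\theta_m$, exceeds $\pi/2$. In that case $\theta=\sum_{i<m}\theta_i<\pi/2$. Put
$$\phi(t)=\frac{\sin^3t}{\cos t}=\tan t-\frac12\sin2t,\qquad B=\sum_{i<m}\phi(\theta_i).$$
Then $\phi(\theta_m)=-\phi(\theta)$. Since the tangent is superadditive on $[0,\pi/2)$,
$$\phi(\theta)-B\geq\frac12\sum_{i=1}^m\sin2\theta_i=\frac{|\Pi|}{R^2}.$$
Let $\ell=\sum_{i<m}\eta_i$ and $j=\ell+\eta_m$. The Cauchy-Schwarz inequality gives
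$$\sum_{i<m}\frac{\eta_i^2}{\phi(\theta_i)}\geq\frac{\ell^2}B,\qquad\frac{\eta_m^2}{\phi(\theta)}\leq\frac{\ell^2}B+\frac{j^2}{\phi(\theta)-B}.$$
So the sum in the assertion is at least $-j^2/(8|\Pi|)$.

For general $y$, let $\gamma=(1-|y|^2)^{-1/2}$, and let $L$ be the Lorentz boost of $\R^{3,1}$ with $L(y,1)=(0,1/\gamma)$. Write
$$L(N_i,1)=l_i\,(\widetilde N_i,1),\qquad L(\tau,\nu)=(\widetilde\tau,\widetilde\nu).$$
Since $L$ preserves the Lorentz product, the $\widetilde N_i$ are unit vectors and
$$\la\widetilde N_i,\widetilde\tau\ra=\widetilde\nu,\qquad l_i=\gamma(1-\la y,N_i\ra),\qquad|N_{i+1}-N_i|^2=l_il_{i+1}|\widetilde N_{i+1}-\widetilde N_i|^2 .$$
By continuity in $y$, the $\widetilde N_i$ are ordered counterclockwise about $\widetilde\tau$. The determinant in the assertion equals the determinant of the four vectors $(N_i,1)$, $(N_{i+1},1)$, $(\tau,\nu)$, $(y,1)$, which $L$ preserves. So the coefficient of $\eta_i^2$ is
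$$\gamma^{-3}\,\frac{\det(\widetilde N_i,\widetilde N_{i+1},\widetilde\tau)}{|\widetilde N_{i+1}-\widetilde N_i|^4}.$$
By the first case, the sum is at least $-|\widetilde\tau|\,(\sum\eta_i)^2/(8|\widetilde\Pi|)$, where $\widetilde\Pi$ is the polygon spanned by the $\widetilde N_i$.

Since $|y|\leq\frac12$, we have $|\widetilde\tau|\leq C$, and $L$ acts on the sphere by a $C$-bi-Lipschitz M\"obius transformation. The area of a triangle is the product of its sides divided by four times its circumradius. Triangulating $\Pi$ by diagonals, we conclude that $|\widetilde\Pi|\geq|\Pi|/C$.
\end{proof}

We now complete the proof of the theorem. Formula~\eqref{theta}, with $N_+$ and $N_-$ replaced by $(p-x)/\rho$ and $(p'-x)/\rho$, defines $\vartheta$ for $p\neq p'$. By item~{\it 3} of Lemma~\ref{pot}, the form $\beta=w(f)\,\eta^2\vartheta$ extends by zero across the diagonal as a $C^1$ form, and it is odd. For the same reason $\eta^2d\vartheta$ and $\eta^2df\wedge\vartheta$ extend continuously, so they are locally integrable on $\cS$. By Assertion~\ref{sheet}, $X$ is locally integrable as well.

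On an edge with $m\leq2$, we have $\sum_i\beta(p_{i+1},p_i)=0$ because $\beta$ is odd. If $m\geq3$, then~\eqref{theta}, Assertion~\ref{edge} and item~{\it 2} of Lemma~\ref{pot} give
$$\sum_i\beta(p_{i+1},p_i)(\tau)\leq\frac{C\,w(f)}{a|\Pi|}\,(2a|\Pi|\tau_3)^2=4C\,w(f)\,a|\Pi|\tau_3^2 .$$
By Lemma~\ref{stokes}, $\int_{\cS}d\beta\leq C\int w(f)\,d\mu$. On the other hand, on the sheets,
$$d\beta=\Big(w(f)\,\eta^2\dv(GQZ)+2w(f)\,GQ\,\eta\,d\eta(Z)+w'(f)\,\eta^2GQ\,df(Z)\Big)dA .$$
By Assertion~\ref{sheet}, the sum of the first two terms is at least $w(f)(\frac18X-CY)$. By~\eqref{inward}, the third term is nonnegative where $w'(f)\leq0$. The theorem follows, with $\sigma=8\,\eta^2GQ\,|df(Z)|\,dA$.
\qed

\section{The proof of the Flux Theorem.}\label{s5}

\noindent{\it Proof of Theorem~\ref{main}.}
We begin with the main implication of item~{\it \ref{i1}}. Suppose that $e_3\perp V_\infty(M)$. Then the forces of $M$ in $O=\rth-K$ are horizontal for some compact set $K$.

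A properly embedded $CMC$ surface of revolution is a sphere or a Delaunay surface. A neck of radius $R$ on a Delaunay surface bounds a disk in $\Wb$, and its flux is a vector of length $2\pi R(1-R)\neq0$ along the axis. So the implication is clear for these surfaces. Assume that $M$ is not a surface of revolution, and let
$$\cE(t)=\mu(\{f\leq t\}).$$
This function is finite and nondecreasing. Choose $t_0\geq1$ so that $f(x,\rho)\geq t_0$ implies $x\in O'$.

\begin{assertion}\label{ode}
There is a finite constant $C_0$, depending on $M$ and $K$, such that for $t\geq t_0+1$ and $0<\delta\leq t$,
\begin{equation}\label{key}
\cE(t)\leq\frac C\delta\,\big(\cE(t+\delta)+C_0\big)^{1/2}\,\min\{\cE(t+\delta),\,t^3\}^{1/2}.
\end{equation}
\end{assertion}

\begin{proof}
Let $\chi_0$ and $\chi$ be smooth nonincreasing functions such that $\chi_0$ falls from $1$ to $0$ on $[t_0,t_0+1]$, $\chi$ falls from $1$ to $0$ on $[t,t+\delta]$, and $|\chi'|\leq2/\delta$. The test form
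$$\alpha=\chi(f)\,dx_3-d(\chi_0(f)\,x_3)$$
is supported in $\{f\geq t_0\}$. By Lemmas~\ref{bal} and~\ref{pot},
\begin{equation}\label{cacc}
\cE(t)\leq\int\chi(f)\,d\mu=J(\alpha)=-\int_{\cS}\eta\,d\alpha\leq\frac2\delta\int_{\cS\cap\{t\leq f\leq t+\delta\}}|\eta\,df(\xi)|\,dA .
\end{equation}

From $|\nabla^Sf|\leq1+b|u|/(2\sqrt\rho)$ and~\eqref{ineq}, we have $|\nabla^Sf|^2\leq C\min\{1,\Lambda\}/\rho$. Using~\eqref{ineq} again, together with $a\leq\rho$ and $s\leq1$,
$$XY=\frac{2\Lambda\,\eta^2q(\xi,\xi)}{a^2s^2}\geq\frac{\Lambda\,\eta^2|\xi|^2}{a^2\,T}\geq\frac{\eta^2|\xi|^2}\rho,\qquad X\rho s\geq\frac{\Lambda\,\eta^2}\rho .$$
Since $|\xi|\leq1$, these two bounds give
\begin{equation}\label{two}
|\eta\,df(\xi)|\leq C\sqrt X\,\min\{\sqrt Y,\sqrt{\rho s}\}.
\end{equation}

Now apply Theorem~\ref{hardy} with $w=(1-\chi_0)\psi$, where the functions $\psi\leq1$ are smooth, nonincreasing, and decrease to the characteristic function of $(-\infty,t+\delta]$. Since $w'\leq|\chi_0'|$, we obtain
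\begin{equation}\label{Xb}
\int_{\cS\cap\{t_0+1\leq f\leq t+\delta\}}X\,dA\leq C\,\cE(t+\delta)+C_0,\qquad C_0=\int|\chi_0'(f)|\,d\sigma<\infty .
\end{equation}
Insert~\eqref{two} in~\eqref{cacc} and use the Cauchy-Schwarz inequality. The assertion follows from~\eqref{Xb} and~\eqref{vol}.
\end{proof}

We use the two terms of the minimum in turn. Let $\widehat\cE=\cE+C_0$ and $R\geq t_0+1$. For $R\leq t<t+\delta\leq2R$, inequality~\eqref{key} gives
$$\widehat\cE(t)\leq\frac18\,\widehat\cE(t+\delta)+\frac{CR^3}{\delta^2}+C_0 .$$
Iterate this along the points $(2-2^{-j})R$, $j\geq0$. Since $\widehat\cE(2R)$ is finite, we find that $\widehat\cE(R)\leq C(R+C_0)$. On the other hand,~\eqref{key} with $t=\delta=R$ gives
$$\cE(R)\leq\frac CR\,\widehat\cE(2R).$$
Applied once, this shows that $\cE$ is bounded. Applied again, it shows that $\cE(R)\to0$ as $R\to\infty$. Since $\cE$ is nondecreasing, $\mu=0$.

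Therefore every sheet is horizontal. The height $c_3$ of the center $c$ is continuous on $M$, and it is constant on each two-dimensional stratum. The closures of these strata form a locally finite cover of the connected surface $M$, so $c_3$ is constant. After a translation, $\cC\subset P=\{x_3=0\}$.

Thus $W$ is a union of balls of radius less than one centered on $P$. It meets each vertical line in a symmetric interval of length at most two, or not at all. For $p\in M$ we have $p_3=\rho N_3$, so $M$ meets $P$ orthogonally. If $p_3\neq0$, then the open segment from $p$ to its mirror image lies in $W$. It follows that $M$ is a symmetric bigraph over $\Delta=\Wb\cap P$, of height at most one. This proves the main implication.

Conversely, suppose that $P$ is a plane of Alexandrov symmetry. We claim that $e_3\perp V(M)$. The map $\pi(x',x_3)=(x',h(x'))$ retracts $\Wb$ onto $M\cap\{x_3\geq0\}$. The form $\Phi_3$ is invariant under reflection in $P$, so $\int_\gamma\Phi_3=\int_{\pi(\gamma)}\Phi_3$ for every cycle $\gamma\subset M$ transverse to $P$. If $\gamma$ bounds in $\Wb$, then $\pi(\gamma)$ bounds in $M$, and the integral is zero. This proves the claim and completes the proof of item~{\it \ref{i1}}.

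We have shown that every vector orthogonal to $V_\infty(M)$ is orthogonal to $V(M)$. Hence the two spaces are equal. Suppose $\dim V(M)\leq1$ and $M$ is not a surface of revolution. The argument above, applied in two independent directions, shows that $\cC$ lies in a line. Then $W$ is a union of balls centered on this line, so $M$ is a surface of revolution after all. Item~{\it \ref{i2}} now follows from item~{\it \ref{i1}} and the fluxes of the sphere and the Delaunay surfaces.

Finally we prove item~{\it \ref{i3}}. Suppose $e_3\perp\cF(M)$. By item~{\it \ref{i1}}, $M$ is a symmetric bigraph over a horizontal domain $\Delta$. If $\Delta$ were not simply-connected, then some component $\gamma$ of $\partial\Delta$ would bound an open planar disk $U$ disjoint from $\Delta$. Along $\gamma$ the normal $N$ is horizontal and points into $U$. With the counterclockwise orientation,
$$\la F(\gamma),e_3\ra=-{\rm Length}(\gamma)-2\,{\rm Area}(U)\neq0,$$
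a contradiction. Conversely, if $M$ is a symmetric bigraph over a simply-connected domain $\Delta$, then $\Wb$ is simply-connected, and so $\cF(M)=V(M)\neq\rth$. In this case $M$ is the double of $\Delta$, which has genus zero.
\qed

\noindent{\it Proof of Corollary~\ref{cor}.}
If $M$ is compact, then $V_\infty(M)=0$. If $M$ has $k\geq1$ ends, with $k$ finite, then $V_\infty(M)$ lies in the span of the fluxes of these ends. Their sum is zero, so $\dim V_\infty(M)\leq k-1$. Item~{\it 1} follows from Theorem~\ref{main}.

Suppose $M$ has exactly one limit end, and let $K$ be a compact subsurface with the same genus as $M$. Every simple closed curve in $M-K$ separates $M$. One of its two sides has only finitely many ends, all of them annular. So $V_\infty(M)$ lies in the span of the fluxes of the annular ends, and item~{\it 2} follows from Theorem~\ref{main}.
\qed

Since the constant $C$ in~\eqref{key} does not depend on $M$, the proof has a local form. Here we regard $s$ as a function defined almost everywhere on $M$.

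\begin{theorem}\label{local}
There is a universal constant $C$ with the following property. Suppose $M$ is not a surface of revolution, $R\geq C$, and the forces of $M$ in $\B(R)$ are horizontal. Then
$$\int_{M\cap\B(R/4)}s^2\,|\nabla c_3|^2\,dA_M\leq Ce^{-R/C}.$$
\end{theorem}

\begin{proof}
Take $O=\B(R)$ and $\chi_0=0$ in the proof of Assertion~\ref{ode}. Then~\eqref{key} holds with $C_0=0$ whenever $R/3\leq t<t+\delta\leq2R/3$. The iteration above gives $\cE(R/2)\leq CR$. For a sufficiently large universal $\delta$, inequality~\eqref{key} also gives $\cE(t)\leq\frac12\cE(t+\delta)$. Hence $\cE(R/3)\leq Ce^{-R/C}$.

Let $E_1,E_2$ be a principal frame at $p_\pm$. The vectors $s\,dc(E_2)$ and $\lambda_2\,\omega\times E_1$ are both orthogonal to $\omega$ and $E_1$, and their $E_2$-components agree up to sign. So they agree up to sign, and the same holds with the indices exchanged. Taking third components gives
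$$s^2|\nabla c_3|^2\,dA_M=s\,q_\pm(\xi,\xi)\,dA .$$
The sum of these two expressions is $Y\,dA$. For $R$ large, $c$ maps $M\cap\B(R/4)$ into $\{f\leq R/3\}$, so the integral in the theorem is at most $\cE(R/3)$.
\end{proof}

\begin{remark}{\rm
Meeks and Tinaglia~\cite[Theorem 3.3]{mt} divide the minimal elements $\Sigma$ of their space of translational limits into three classes: Delaunay surfaces, the other surfaces with a plane of Alexandrov symmetry, and the rest. These have lower area growth of order $R$, $R^2$ and $R^3$, respectively. For embedded $\Sigma$, item~{\it \ref{i2}} of the Flux Theorem identifies this exponent with $\dim V(\Sigma)$. Stated in terms of forces, the same trichotomy holds for every connected, noncompact, properly embedded $CMC$ surface.}
\end{remark}

\end{document}
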